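\documentclass[12pt]{article}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{amssymb,amsmath,amsfonts,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\def\df#1{{\em #1\/}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\NN{\mathbb{N}}
\def\SS{\mathbb{S}}
\def\eg{\widehat{g}}
\def\Forb{\mathrm{Forb}}

\begin{document}
\title{The Number of Obstructions for Embedding Graphs into Surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The number of minimal forbidden minors for a surface is studied as a function of the genus.
For the nonorientable surface of genus $h$, it is shown to be $h!$ up to a factor exponential in $h$.
For the orientable surface of genus $g$, it is at least $2^{8g^2/3-O(g)}$.
In addition, Glover's conjecture that every obstruction for nonorientable genus $h$ is a union of $h+1$ Kuratowski subgraphs is disproved for every $h\ge7$.
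\end{abstract}

\section{Introduction}

For a surface $\SS$, let $\Forb(\SS)$ be the set of minor-minimal graphs that do not embed into $\SS$, taken up to isomorphism. Its members are called \df{obstructions}. This set is finite by a theorem of Robertson and Seymour~\cite{gm8}, but its cardinality is known for only two surfaces. The sphere has two obstructions, and the projective plane $\NN_1$ has 35 \cite{archdeacon-1981,glover-1979}. More than 17,000 have been found for the torus $\SS_1$ \cite{myrvold}. For the Klein bottle $\NN_2$, Mohar and \v{S}koda~\cite{mohar-skoda} proved that exactly 668 obstructions have connectivity two, far fewer than Glover had predicted.

It is natural to ask how fast these numbers grow with the genus. By pasting Kuratowski graphs together at vertices, one gets exponentially many obstructions for $\NN_h$, and we are not aware of an earlier superexponential lower bound. Upper bounds come from estimates on the order of an obstruction. Seymour~\cite{seymour} gave a doubly exponential one. The recent bound $h^{2+o(1)}$ of Houdaigoui and Kawarabayashi~\cite{hk} yields $|\Forb(\NN_h)|\le 2^{h^{2+o(1)}}$.

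In this paper, we determine the growth for nonorientable surfaces. Our main result (Theorem~\ref{th-main}) is that there is a constant $c$ such that
$$c^{-h}\,h!\ \le\ |\Forb(\NN_h)|\ \le\ c^{h}\,h!\qquad\text{for every } h\ge1.$$
In particular, $\log|\Forb(\NN_h)|\sim h\log h$. The same estimate holds for topological obstructions and for graphs that are critical for Euler genus. It also tells us something about a typical obstruction: almost every graph in $\Forb(\NN_h)$ has only $O(h/\log h)$ disjoint Kuratowski subgraphs.

The upper bound is proved in Sect.~\ref{sc-terminals}--\ref{sc-upper}. It rests on an encoding that spends about $\log_2 h$ bits per crosscap and a bounded number of bits per edge, so we first have to show that obstructions have $O(h)$ edges. One step of this argument uses well-quasi-ordering, and the constant $c$ is not explicit. The lower bound is proved in Sect.~\ref{sc-lower}. We take an arbitrary obstruction contained in a random cubic graph whose Euler genus is slightly larger than $h$. We then show that this obstruction determines the cubic graph up to exponentially many possibilities.

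Orientable surfaces behave differently. In Sect.~\ref{sc-orientable}, we combine known results on projective-planar graphs and on pseudolines to see that $|\Forb(\SS_g)|\ge2^{8g^2/3-O(g)}$. Thus, for large $g$, the surface $\SS_g$ has far more obstructions than the nonorientable surface with the same Euler characteristic. We do not prove a matching upper bound in this case.

The last section concerns another prediction of Glover. His \df{Kuratowski covering conjecture} asserts that every minimal forbidden subgraph for $\NN_h$ is the union of $h+1$ Kuratowski subgraphs, with further requirements on the unions of two or three of them. Hur~\cite{hur} verified it for graphs with fewer than ten vertices. In Sect.~\ref{sc-covers}, we derive from the dodecahedron an obstruction for $\NN_7$ that cannot be covered with fewer than ten Kuratowski subgraphs. It follows that the conjecture fails for every $h\ge7$, even without the further requirements.

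\section{Preliminaries}
\label{sc-preliminaries}

We follow~\cite{mohar-book} for graphs on surfaces. Loops and parallel edges are allowed. Obstructions are simple, have minimum degree at least 3, and have no planar components. A \df{Kuratowski subgraph} is a subdivision of $K_5$ or $K_{3,3}$. Logarithms are natural unless a base is shown, and all constants implicit in the $O$-notation are absolute.

It is convenient to describe embeddings by flags~\cite{lins}. An edge has two ends and two sides, and a \df{flag} is a choice of an edge, an end, and a side. Two flags of an edge form an \df{end pair} if they have the same end, and a \df{side pair} if they have the same side. An \df{embedding} $\Pi$ is a third partition of the flags into pairs, called \df{corners}. We require that, at each vertex, the corners and end pairs form a single cycle, the \df{rotation cycle}. The \df{$\Pi$-faces} are the cycles formed by corners and side pairs; an isolated vertex also counts as a face. The three pairings together form the \df{flag graph}, which is bipartite if and only if $\Pi$ is orientable.

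Let $c(G)$ be the number of components of $G$, and let $\beta(G)=|E(G)|-|V(G)|+c(G)$. If $\Pi$ has $f$ faces, then its \df{Euler genus} is
\begin{equation}
\label{eq-euler}
\eg(\Pi)=\beta(G)+c(G)-f.
\end{equation}
The minimum over all embeddings is denoted by $\eg(G)$. Geometrically, $\Pi$ is a cellular embedding into a disjoint union of closed surfaces. The embedding induced on a subgraph $H$ is denoted by $\Pi|H$. We call $\Pi$ an \df{$h$-embedding} if $\eg(\Pi)<h$, or if $\eg(\Pi)=h$ and $\Pi$ is nonorientable. The following facts are standard.

\begin{lemma}
\label{lm-basic}
\begin{enumerate}[label=\rm(\roman*)]
\item A graph embeds into $\NN_h$ if and only if it has an $h$-embedding.
\item If $H_1,\dots,H_t$ are disjoint subgraphs of a $\Pi$-embedded graph, then $\sum_i\eg(\Pi|H_i)\le\eg(\Pi)$.
\item Inserting an edge into an embedding, in any way, increases its Euler genus by at most~$2$. Identifying two vertices increases the Euler genus of a graph by at most $2$.
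\item If $G\in\Forb(\NN_h)$, then $\eg(G)\ge h$ and $G$ embeds into $\NN_{h+2}$.
\item If $G$ is an obstruction for some surface and $|U|\le2$, then no nontrivial $U$-bridge of $G$ is planar after its attachments are made adjacent.
\end{enumerate}
\end{lemma}

Let $\nu(G)$ be the maximum number of edge-disjoint cycles in $G$.

\begin{lemma}
\label{lm-cycles}
Every graph $G$ satisfies $\eg(G)\le\beta(G)-\nu(G)$.
\end{lemma}

\begin{proof}
Take $\nu(G)$ edge-disjoint cycles and select one side of each of their edges. Whenever one of the cycles passes through a vertex, make the two selected flags a corner. At each vertex, these corners and the end pairs form disjoint paths, which can be completed to a rotation cycle. In the resulting embedding, the chosen cycles are faces. Each component has at least one more face, since no edge has both sides selected. Now apply~(\ref{eq-euler}).
\end{proof}

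\section{Graphs with terminals}
\label{sc-terminals}

An \df{$s$-graph} is a graph $P$ with distinct \df{terminals} $t_1,\dots,t_s$ such that each component contains a terminal. Let $K$ be a graph disjoint from $P$, and let $\varphi$ map the terminals to $V(K)$, not necessarily injectively. We denote by $P\oplus K$ the graph obtained by identifying each $t_i$ with $\varphi(t_i)$, and we call $P$ a \df{part} of this graph. If $P$ is planar and $G=P\oplus K\in\Forb(\NN_h)$, then Lemma~\ref{lm-basic} gives
\begin{equation}
\label{eq-part}
h\le\eg(G)\le\eg(K)+2s.
\end{equation}

A corner in an embedding of $P\oplus K$ is \df{mixed} if it consists of a flag of $P$ and a flag of $K$. We first show that few mixed corners are needed. The regluing in the proof is in the spirit of Archdeacon's work on the additivity of the nonorientable genus~\cite{archdeacon-1986}.

\begin{lemma}
\label{lm-mixed}
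Let $P$ be an $s$-graph. If $P\oplus K$ embeds into $\NN_h$, then it has an $h$-embedding with at most $16s^2$ mixed corners.
\end{lemma}

\begin{proof}
Let $\Pi$ be an $h$-embedding with the fewest mixed corners. If $\Pi$ is nonorientable, fix a one-sided cycle $C$; otherwise let $C$ be empty. For each vertex $x$ in the image of $\varphi$, we cut the rotation cycle at $x$ into paths. If $x\in V(C)$, we remove the two end pairs belonging to $C$. Otherwise we remove one arbitrary end pair. The resulting paths are called \df{zones}. There are at most $2s$ zones, and they contain all mixed corners.

Suppose that we change the corners so that each zone remains a path on the same flags with the same ends, and so that the number of faces does not drop. We claim that the result is an $h$-embedding. Its Euler genus is at most $\eg(\Pi)$. If $\Pi$ is nonorientable, then its flag graph has an odd closed walk that follows $C$ and uses each zone either entirely or not at all. The zones keep their lengths, so the new flag graph has an odd closed walk as well. This proves the claim.

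A \df{segment} is a subpath of a face that consists of flags of $P$ and joins two mixed corners. Every mixed corner is at the end of exactly one segment. Below, the letter $p$ denotes flags of $P$ and $k$ denotes flags of $K$.

Suppose that a segment joins corners $p_1k_1$ and $p_2k_2$ of one zone, and that this zone has a third mixed corner. Replace the first two corners by $p_1p_2$ and $k_1k_2$. This gains a face and removes two mixed corners. The zone either remains a path or splits into a path and a cycle, each containing one of the new corners. In the latter case, exchange partners between the third mixed corner and the new corner in the other piece. This restores the path, keeps the number of mixed corners, and loses at most one face. In both cases we contradict the choice of $\Pi$. Hence each zone contains both ends of at most one segment.

Suppose next that five segments join the same two distinct zones. Direct both zones. Among the five segments there are two, with end corners $p_1k_1,p_2k_2$ and $p_1'k_1',p_2'k_2'$, such that $p_ik_i$ and $p_i'k_i'$ point in the same direction along the $i$th zone, for $i=1,2$. Replace these corners by $p_ip_i'$ and $k_ik_i'$, for $i=1,2$. In each of the two zones, this reverses a subpath. The old corners were in at most two faces. The new ones are in at least two, because the two segments now form a face by themselves. This is again a contradiction.

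Thus there are at most $2s+4\binom{2s}{2}\le8s^2$ segments.
\end{proof}

When taking minors of $s$-graphs, we do not delete terminals or contract edges between them. An edge with one terminal end is contracted to that terminal. We need the labeled form of the graph minor theorem.

\begin{theorem}[Robertson and Seymour~\cite{gm20}]
\label{th-wqo}
For each $s$, every infinite set of $s$-graphs has two members such that one is a minor of the other.
\end{theorem}

Let $F(s)$ be the supremum of $|E(P)|$ over all planar parts $P$, with at most $s$ terminals, of graphs in $\bigcup_{h\ge1}\Forb(\NN_h)$.

\begin{lemma}
\label{lm-finite}
$F(s)$ is finite for every $s$.
\end{lemma}

\begin{proof}
It suffices to consider parts with exactly $s$ terminals. A \df{frame} is a compact, possibly disconnected surface $\Sigma$ of total Euler genus at most $2s$, with at most $9s^2$ marked points on its boundary. Each marked point is labeled by a subset of $\{1,\dots,s\}$, and every component and every boundary circle must contain a marked point. There are finitely many frames up to label-preserving homeomorphism.

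An $s$-graph \df{fits} $\Sigma$ if the following can be done. We remove its terminals, reattach each edge end that was at $t_i$ to some marked point whose label contains $i$, and draw the rest of the graph in the interior of $\Sigma$ without crossings. The \df{type} of an $s$-graph is the set of frames that it fits. There are finitely many types. By Theorem~\ref{th-wqo}, it is enough to prove that if $P$ is planar and $G=P\oplus K\in\Forb(\NN_h)$, then no $s$-graph $P'$ that is a proper minor of $P$ has the same type as $P$.

Suppose that $P'$ does. As $P'\oplus K$ is a proper minor of $G$, it has an $h$-embedding as in Lemma~\ref{lm-mixed}. Let $S$ be the corresponding union of closed surfaces. In the rotations at the vertices $\varphi(t_i)$, the edge ends of $P'$ form at most $8s^2+s$ maximal intervals. Move each interval to a new vertex, joined to the old one by a new edge, which we call a \df{link}. We obtain a graph cellularly embedded in $S$. It consists of $K$, a graph $P^*$ disjoint from $K$, and the links.

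Let $\Sigma$ be a regular neighborhood of $P^*$, together with all faces whose boundary lies in $P^*$. Mark the points where the links leave $\Sigma$. If a link leads to $x\in V(K)$, label its marked point by $\{i\mid\varphi(t_i)=x\}$. By Lemma~\ref{lm-basic}(ii) and~(\ref{eq-part}), the Euler genus of $\Sigma$ is at most $h-\eg(K)\le2s$. Hence $\Sigma$ is a frame, and $P'$ fits it. Therefore $P$ fits it too. Redraw the inside of $\Sigma$ using $P$ and contract the links. This embeds $G$ into $S$, and hence into $\NN_h$, a contradiction.
\end{proof}

\section{Nested cycles in planar parts}
\label{sc-nested}

The next lemma limits the depth of a planar part. The idea of bounding the number of nested cycles by the logarithm of the size of a separator is due to Houdaigoui and Kawarabayashi~\cite{hk}. A related growth argument appears in~\cite{seymour-thomas}. We give a direct proof of the form that we need.

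\begin{lemma}
\label{lm-nested}
Let $G=P\oplus K\in\Forb(\NN_h)$, where $P$ is an $s$-graph drawn in the sphere. Let $C_1,\dots,C_d$ be disjoint cycles of $P$ bounding closed disks $D_1\subset\dots\subset D_d$. If $D_d$ contains no terminal, then $d=O(\log 2s)$.
\end{lemma}

\begin{proof}
Let $H$ be the plane graph obtained from $P\cap D_d$ by adding a vertex outside $D_d$, adjacent to all vertices of $C_d$. Then $H$ is 3-connected. Otherwise, take a smallest vertex-cut $U$ and a component of $H-U$ that avoids the wheel on $C_d$. This component gives a $U$-bridge of $G$ that contradicts Lemma~\ref{lm-basic}(v).

Thus the faces of $H$ are bounded by induced cycles, and two of them meet in at most a vertex or an edge. For a face $f$, let $N(f)$ be the union of the boundaries of all faces that meet $f$. By going around $f$, we see that its boundary has exactly one bridge in $N(f)$.

Let $e$ be an edge of $C_1$ and let $\Pi$ be an $h$-embedding of $G-e$. Put $J=\lfloor(d-12)/10\rfloor$; we may assume that $J\ge1$. For $1\le j\le J$, the \df{$j$th band} consists of the faces of $H$ between $C_{10j}$ and $C_{10j+10}$. A face in one of the bands is \df{broken} if its boundary is not $\Pi$-facial. A vertex is \df{bad} if it lies on a broken face, and \df{good} otherwise.

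If $f$ is broken, then $\eg(\Pi|N(f))>0$. Indeed, a cycle with one bridge is facial in every embedding into the sphere, and $N(f)$ contains all edges incident with vertices of $f$. Let $\F$ be a maximal set of broken faces whose graphs $N(f)$ are pairwise disjoint. These graphs are also disjoint from $K$, so Lemma~\ref{lm-basic}(ii) and~(\ref{eq-part}) give $|\F|\le2s$. Let $n_j$ be the number of faces of $\F$ in the $j$th band. We shall prove that
\begin{equation}
\label{eq-growth}
n_j\ge1\qquad\text{and}\qquad n_1+\dots+n_{j-1}\le32\,n_j .
\end{equation}
This implies that $(33/32)^{J-1}\le2s$, which proves the lemma.

Fix $j$ and a point $o$ inside $C_1$. We first find a curve around $o$ with few bad vertices. Let $R$ be the vertex-face incidence graph of $H$, drawn in the plane. By following $C_{10j+5}$ through its vertices and the faces just inside its edges, we obtain a closed walk in $R$ that winds once around $o$. By the maximality of $\F$, each bad vertex on this walk is joined to a face of $\F$ by a path in $R$ of length at most 7. Such a path contains at most four vertices of $H$, and it lies strictly between $C_{10j+1}$ and $C_{10j+9}$. At each bad vertex, insert into the walk a detour along this path and back.

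If there are any detours, their far ends cut the walk into subwalks with at most eight bad vertices each. Whenever the same face occurs twice as a cutting point, split the closed walk there and keep a part with odd winding number. At the end, at most $n_j$ subwalks remain. Splitting further at repeated vertices of $R$, we obtain in all cases a cycle
$$\Gamma=v_1f_1v_2f_2\dots v_mf_m$$
of $R$ that has odd winding number and contains $b\le8n_j$ bad vertices. It has $D_{10j+1}$ in its interior. Write $G=I\cup L$, where $I$ is the subgraph drawn in the closed disk bounded by $\Gamma$, and $I\cap L=\{v_1,\dots,v_m\}$. Note that $e\in E(I)$. Let $Z$ be the cycle formed by new edges $z_i=v_iv_{i+1}$. If $L\cup Z$ is embedded so that $Z$ bounds a face, then $I$ can be drawn in that face, and we get an embedding of $G$.

Whenever both $v_i$ and $v_{i+1}$ are good, $f_i$ is a $\Pi$-face, and we draw $z_i$ across it. The side of $z_i$ facing $I$ is called \df{inner}. At a good vertex, all corners of $\Pi$ are those of the plane graph $H$. Hence, if both $z_{i-1}$ and $z_i$ have been drawn, then the edges between their inner sides at $v_i$ are precisely the edges of $I$ at $v_i$.

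Suppose that $n_j=0$. Then $b=0$ and all of $Z$ has been drawn. This cycle separates the surface, with $I-e$ on one side and $L$ on the other. Replacing the first side by a disk, we embed $G$ into a connected summand of the surface, and hence into $\NN_h$. This contradiction shows that $n_j\ge1$.

In general, delete the edges of $I$ and the vertices of $I$ that are not on $Z$. The remaining graph is disjoint from $N(f)$ for each $f\in\F$ in the first $j-1$ bands. So its embedding has Euler genus at most $h-(n_1+\dots+n_{j-1})$. At most $2b$ edges of $Z$ are missing. Choose an inner side for each of them and insert them one by one, so that the inner flags of $z_{i-1}$ and $z_i$ form a corner at every $v_i$. This is possible since each end of a new edge can be placed in any corner, with its two flags in either order. Now $Z$ is facial. By Lemma~\ref{lm-basic}(iii) and (iv),
$$h\le\eg(G)\le h-(n_1+\dots+n_{j-1})+4b.$$
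As $b\le8n_j$, this proves~(\ref{eq-growth}).
\end{proof}

\section{The upper bound}
\label{sc-upper}

The preceding lemmas are combined by a recursion that is familiar from the theory of kernelization~\cite{meta}.

\begin{lemma}
\label{lm-linear-part}
$F(s)=O(s)$.
\end{lemma}

\begin{proof}
Let $P$ be a planar part as in the definition of $F(s)$, and let $w$ be its tree-width. By the planar grid theorem~\cite{rst}, $P$ has a grid minor of side $\Omega(w)$. If $w$ is a sufficiently large multiple of $d\sqrt{s}$, this grid yields $s+1$ disjoint closed disks, each bounded by the outermost of $d$ disjoint nested cycles. One of the disks contains no terminal. Lemma~\ref{lm-nested} thus gives $w=O(\sqrt s\log2s)$.

A graph of tree-width $w$ has a separation of order at most $w+1$ in which each side has at most two thirds of a prescribed vertex set outside the separator~\cite{gm2}. Apply this to the terminals of $P$. After the separator is added to the terminals, both sides are planar parts of the same obstruction. Since $F$ is nondecreasing, for every $s$ beyond some constant $s_0$ there are integers $a,b$ such that
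$$F(s)\le F(a)+F(b),\qquad \tfrac14s\le a,b\le\tfrac34s,\qquad s\le a+b\le s+2s^{2/3}.$$
If $s_0$ is large enough, then $a^{3/4}+b^{3/4}\ge(4/3)^{1/4}s^{3/4}\ge s^{3/4}+2s^{2/3}$. By Lemma~\ref{lm-finite}, there is a constant $A$ such that $F(s)\le A(s-s^{3/4})$ for $s_0/4\le s\le s_0$. By induction, the same inequality holds for all larger $s$.
\end{proof}

\begin{lemma}
\label{lm-linear}
Every graph in $\Forb(\NN_h)$ has $O(h)$ edges.
\end{lemma}

\begin{proof}
We use two separator theorems. An $n$-vertex graph of orientable genus $g$ can be made planar by deleting $O(\sqrt{gn})$ vertices~\cite{djidjev}. An $n$-vertex planar graph can be broken into components of order at most $r$ by deleting $O(n/\sqrt r)$ vertices~\cite{lipton}.

Let $G\in\Forb(\NN_h)$ have $m$ edges, and embed it into $\NN_{h+2}$. Expand its vertices into trees so as to obtain an embedded cubic graph $Q$ with at most $2m$ vertices. Apply the two theorems to the lift of $Q$ in the orientable double cover $\SS_{h+1}$, and delete from $Q$ the projections of the deleted vertices. The remaining components have order at most $r$, and at most $h+2$ of them are nonplanar. Delete those too. This shows that $Q-D$ is planar for a set $D$ of $O(\sqrt{hm}+m/\sqrt r+hr)$ edges.

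Let $P$ be obtained from $Q-D$ by contracting the remaining edges of the trees. Declare a vertex of $P$ to be a terminal if it contains an end of an edge of $D$. Then $P$ is a planar part of $G$ with at most $2|D|$ terminals, and it misses at most $|D|$ edges of $G$. By Lemma~\ref{lm-linear-part}, there is a constant $c$ such that
$$m\le|D|+F(2|D|)\le c\,(\sqrt{hm}+m/\sqrt r+hr).$$
Taking $r=\lceil4c^2\rceil$, we conclude that $m=O(h)$.
\end{proof}

It remains to count graphs with few edges and given Euler genus. We refine the usual encoding by a spanning tree and a dual spanning tree.

\begin{lemma}
\label{lm-encoding}
The number of graphs without isolated vertices that have at most $m$ edges, have Euler genus at most $k$, and contain $t\ge0$ disjoint Kuratowski subgraphs is at most $2^{O(m)}m^{k-t}$.
\end{lemma}

\begin{proof}
We may join the components by fewer than $m$ marked cutedges, so it suffices to count connected graphs. Let $G$ be one of them, with an embedding of Euler genus $k'\le k$. In the $i$th Kuratowski subgraph, repeatedly delete an edge that lies on two distinct faces of its induced embedding. This preserves the induced Euler genus. We end with a connected subgraph $U_i$ that has one face and is not a tree.

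Extend $U_1\cup\dots\cup U_t$ to a connected spanning subgraph $U$ without creating new cycles. Then $U$ has one face, so its complement in the surface is connected. Hence the dual of $G$ has a spanning tree that avoids the edges of $U$. Deleting the edges of this tree from $G$ leaves a subgraph $G_0\supseteq U$ whose only face is a disk. By~(\ref{eq-euler}), $\beta(G_0)=k'$. Let $T$ be a spanning tree of $U$. It contains a spanning tree of each $U_i$. Choose an edge $e_i\in E(U_i)\setminus E(T)$ for each $i$.

Walk around $T$ and write down a word of length $O(m)$ over a fixed alphabet. The word records the plane tree $T$, which of its edges lie in $U_1\cup\dots\cup U_t$, and the positions of the ends of the $k'$ edges of $G_0-E(T)$. For each such end, it also records whether the edge is twisted relative to $T$ and whether it is one of $e_1,\dots,e_t$. The word determines each $e_i$, because its ends are the only two of their kind on the subtree $T\cap U_i$. The remaining ends can be paired in at most $(2m)^{k'-t}$ ways, and $k'\le m$. These data determine $G_0$ with its embedding. The other edges of $G$ are noncrossing chords of its face, and they are described by one more word of length $O(m)$.
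\end{proof}

\section{Obstructions in cubic graphs}
\label{sc-lower}

For the lower bound, we begin with a large supply of graphs whose Euler genus is close to their cycle rank.

\begin{lemma}
\label{lm-cubic}
For every large even $n$, there are at least $2^{-O(n)}n^{n/2}$ nonisomorphic simple cubic graphs of order $n$, none of whose embeddings has more than $7n/\log n$ faces.
\end{lemma}

\begin{proof}
Choose uniformly one of the $(3n-1)!!$ pairings of $3n$ half-edges, three at each vertex. The resulting graph is simple with probability $e^{-2}+o(1)$ \cite{bollobas}. For $j\le n/2$, the expected number of cycles of length $j$ is at most $(6n)^j/(2n)^j=3^j$. Put $\ell=\frac12\log_3n$. By Markov's inequality, with probability $1-o(1)$ there are at most $n^{3/4}$ cycles of length at most $\ell$. An isomorphism class arises from at most $6^nn!$ pairings. So at least
$$\frac{(3n-1)!!}{10\cdot6^n\,n!}\ge2^{-O(n)}n^{n/2}$$
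nonisomorphic simple cubic graphs have at most $n^{3/4}$ such cycles.

In an embedding of one of these graphs, each facial walk contains a cycle, and each cycle is contained in at most two facial walks. The lengths of the facial walks add up to $3n$. Thus the number of faces is at most $2n^{3/4}+3n/\ell\le7n/\log n$.
\end{proof}

A vertex of degree $d$ can be expanded into a cubic tree in roughly $d^d$ ways. A minor with large degrees may therefore be shared by very many cubic graphs. The next lemma shows that such a minor has many edge-disjoint cycles. Its proof uses nonbacktracking walks, as does the Moore bound for irregular graphs~\cite{ahl}.

\begin{lemma}
\label{lm-degrees}
Let $H$ be a simple graph with $m$ edges and minimum degree at least $3$, and let $\nu=\nu(H)$. Then
$$\sum_{v\in V(H)}d(v)\log d(v)=O(m+\nu\log m).$$
\end{lemma}

\begin{proof}
Call a spanning subgraph \df{even} if all its degrees are even. We claim that every even subgraph $H'$ with at least one edge has a cycle $C$ such that
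\begin{equation}
\label{eq-light}
\prod_{v\in V(C)}(d'(v)-1)\le m^6,
\end{equation}
where $d'$ denotes the degree in $H'$. This is clear if a component of $H'$ is a cycle. Otherwise, start a walk along a fixed edge. At each vertex $v$, continue along one of the other $d'(v)-1$ edges, chosen uniformly. Stop as soon as the probability of the walk is less than $1/m$. This happens after boundedly many steps, and the probability is then at least $1/m^2$. The probabilities of the stopped walks add up to 1, so there are more than $m\ge|V(H)|$ of them. Two have the same last vertex, and their union contains a cycle $C$. The inner vertices of each walk contribute at most $m^2$ to the product in~(\ref{eq-light}), and so do the two common ends. This proves the claim.

Let $\Psi(H')=\prod_v(d'(v)-1)!!$, where $(-1)!!=1$. Deleting the edges of $C$ leaves an even subgraph and divides $\Psi$ by the product in~(\ref{eq-light}). After at most $\nu$ such deletions, no edges remain. Hence $\Psi(H')\le m^{6\nu}$. Since $(d-1)!!\ge(d/2)!\ge(d/2e)^{d/2}$ for even $d$, we get
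$$\sum_vd'(v)\log d'(v)=O(m+\nu\log m).$$
As $d'\log(d/d')\le d$, the same bound holds for $\sum_vd'(v)\log d(v)$.

Now choose $H'$ uniformly at random from the cycle space of $H$. Every edge that is not a cutedge belongs to $H'$ with probability $\frac12$. Taking expectations, we see that the sum of $\log d(u)+\log d(v)$ over all such edges $uv$ is $O(m+\nu\log m)$. It remains to show that there are at most $2\nu$ cutedges. Contracting all other edges gives a forest. Since $H$ has minimum degree at least 3, each vertex of degree at most 2 in this forest represents a subgraph containing a cycle. There are at most $\nu$ such vertices, so the forest has at most $2\nu$ edges.
\end{proof}

We can now prove the main result.

\begin{theorem}
\label{th-main}
There is a constant $c$ such that $c^{-h}h!\le|\Forb(\NN_h)|\le c^hh!$ for every $h\ge1$.
\end{theorem}

\begin{proof}
By Lemmas~\ref{lm-basic}(iv), \ref{lm-linear}, and~\ref{lm-encoding}, we have $|\Forb(\NN_h)|\le2^{O(h)}h^{h+2}$. This gives the upper bound.

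For the lower bound, we may assume that $h$ is large. Let $n$ be the least even integer with $n/2-7n/\log n>h$. Then $n=2h+O(h/\log h)$. Let $Q$ be one of the graphs from Lemma~\ref{lm-cubic}. We have $c(Q)\le7n/\log n$ and $\beta(Q)=n/2+c(Q)$. Together with~(\ref{eq-euler}), this gives
$$\eg(Q)>h\qquad\text{and}\qquad\beta(Q)\le h+\delta,$$
where $\delta=O(h/\log h)$ depends only on $h$. Assign to $Q$ one of its minors $H\in\Forb(\NN_h)$. There are at least $2^{-O(h)}h^h$ graphs $Q$. It therefore suffices to show that each $H$ is assigned to $2^{O(h)}$ of them.

We have $h\le\eg(H)\le\beta(H)\le\beta(Q)\le h+\delta$. By Lemma~\ref{lm-cycles}, $\nu(H)\le\delta$. In particular, $c(H)\le\delta$, and Lemma~\ref{lm-degrees} yields
\begin{equation}
\label{eq-product}
\prod_{v\in V(H)}(2d(v))^{d(v)}=2^{O(h)}.
\end{equation}

We rebuild $Q$ from $H$ in three steps. First, $Q$ has a subgraph $Q_0$ obtained from $H$ by expanding the vertices into cubic trees and subdividing edges. There are at most $(2d)^d$ cubic trees with $d$ labeled leaves, and there are $2^{O(h)}$ ways to distribute at most $n$ subdividing vertices. By~(\ref{eq-product}), there are $2^{O(h)}$ possibilities for $Q_0$.

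Second, extend $Q_0$ to a spanning subgraph $Q_1$ of $Q$ by attaching pendant trees and by adding a spanning tree of each component that avoids $Q_0$. This is described by a sequence of rooted trees with at most $n$ vertices in total, so there are $2^{O(h)}$ possibilities.

Third, $\beta(Q_1)=\beta(H)$ and $c(Q_1)\le c(Q)+c(H)$. Thus the number of edges still missing is
$$\beta(Q)-\beta(Q_1)+c(Q_1)-c(Q)\le2\delta.$$
They can be chosen in at most $n^{4\delta}=2^{O(h)}$ ways. This completes the proof.
\end{proof}

As in~\cite{mohar-skoda}, let $\Forb^*(\SS)$ be the set of minimal forbidden subgraphs for $\SS$ of minimum degree at least 3, and let $\E_h$ be the set of minor-minimal graphs of Euler genus greater than $h$.

\begin{corollary}
The estimate of Theorem~\ref{th-main} also holds for $|\Forb^*(\NN_h)|$ and for $|\E_h|$.
\end{corollary}

\begin{proof}
The set $\Forb^*(\NN_h)$ contains $\Forb(\NN_h)$. Each of its members has Euler genus at most $h+2$ and arises from an obstruction by splitting vertices, which at most triples the number of edges. So Lemma~\ref{lm-encoding} applies.

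For $\E_h$, the proof of the lower bound is unchanged. Let $G\in\E_h$. If $G$ does not embed into $\NN_{h+1}$, then $G\in\Forb(\NN_{h+1})$. If it does, then the disjoint union of $G$ and $K_5$ belongs to $\Forb(\NN_{h+1})$. Hence $|\E_h|\le2|\Forb(\NN_{h+1})|$.
\end{proof}

\begin{corollary}
There is a constant $c$ such that, for $h\ge2$, the proportion of graphs in $\Forb(\NN_h)$ that contain more than $ch/\log h$ disjoint Kuratowski subgraphs is at most $2^{-h}$.
\end{corollary}

\begin{proof}
By Lemmas~\ref{lm-linear} and~\ref{lm-encoding} and Theorem~\ref{th-main}, the proportion of obstructions that contain $t$ disjoint Kuratowski subgraphs is at most $2^{O(h)}h^{-t}$.
\end{proof}

\section{Orientable surfaces}
\label{sc-orientable}

The edges inserted in the proof of Lemma~\ref{lm-nested} may be twisted, so that proof does not apply to orientable surfaces. In fact, neither Lemma~\ref{lm-linear} nor the upper bound in Theorem~\ref{th-main} holds for them. The examples are minor-minimal projective-planar graphs of given face-width, whose structure was described by Randby~\cite{randby}. We use the following three results.
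\begin{enumerate}[label=(P\arabic*)]
\item A graph embedded in $\NN_1$ with face-width $r\ge3$ has orientable genus $\lfloor r/2\rfloor$. If $r\le2$, its orientable genus is at most 1 (Fiedler, Huneke, Richter, and Robertson~\cite{fhrr}).
\item A simple 3-connected graph embedded in $\NN_1$ with sufficiently large face-width has no other embedding in $\NN_1$, up to homeomorphism (see~\cite{seymour-thomas}).
\item Up to homeomorphism, there are at least $2^{n^2/6-O(n)}$ simple arrangements of $n$ pseudolines in $\NN_1$ (Knuth~\cite{knuth}). Such an arrangement consists of $n$ noncontractible simple closed curves, any two crossing exactly once and no three meeting.
\end{enumerate}

\begin{theorem}
$|\Forb(\SS_g)|\ge2^{8g^2/3-O(g)}$.
\end{theorem}

\begin{proof}
Let $g$ be large, put $r=2g+2$, and take a simple arrangement of $2r$ pseudolines. Since $2r$ is even, the cells can be properly colored black and white. Let $G$ have a vertex in each black cell and an edge through each of the $\binom{2r}{2}$ crossings. The arrangement is the medial graph of $G$.

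A noncontractible curve that meets $G$ only in $j$ vertices can be drawn to cross the arrangement $2j$ times. It crosses every pseudoline, so $j\ge r$. By (P1), $G$ does not embed into $\SS_g$.

Let $e$ be the edge through a crossing $p$, and take a pseudoline containing $p$. There is a noncontractible curve that runs alongside this pseudoline and crosses it only at $p$. We may choose through which pair of opposite cells at $p$ it passes. Away from $p$, it crosses the arrangement $2r-2$ times. The two choices show that both $G-e$ and $G/e$ have face-width at most $r-1$. By (P1), they embed into $\SS_g$. Hence $G\in\Forb(\SS_g)$.

If $G$ were not 3-connected, then, having face-width at least 3, it would contain a planar bridge excluded by Lemma~\ref{lm-basic}(v); see~\cite[Sect.~5.5]{mohar-book}. By (P2), the graph $G$ therefore determines the arrangement. The theorem follows from (P3) with $n=4g+4$.
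\end{proof}

\section{Kuratowski covers}
\label{sc-covers}

Let $B$ be the graph of the dodecahedron. Subdivide each edge $e$ of $B$ by a vertex $s_e$, and add a vertex $a$ adjacent to all thirty vertices $s_e$. We denote the resulting graph by $W$. It has 51 vertices and 90 edges. To embed $W$ and its minors, we cover the neighbors of $a$ by faces of $B$. Face covers were used in a similar way by Mohar~\cite{mohar-apex} to study the genus of apex graphs.

\begin{lemma}
\label{lm-cover}
Let $H$ be a connected plane graph, and let $\F$ be a set of $k+1\ge2$ faces that induces a connected subgraph of the dual. If a new vertex is joined to any set of vertices on the faces of $\F$, then the resulting graph embeds into $\NN_k$.
\end{lemma}

\begin{proof}
Take a spanning tree on $\F$ in the dual, and twist the corresponding $k$ edges of $H$ one at a time. Each twist merges two distinct faces. We obtain an embedding of $H$ into $\NN_k$ in which the faces of $\F$ have become one face. Put the new vertex there.
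\end{proof}

\begin{lemma}
\label{lm-W}
We have $\eg(W)=8$, the graph $W$ embeds into $\NN_8$, and $W\in\Forb(\NN_7)$.
\end{lemma}

\begin{proof}
The dual $B^*$ of $B$ is the icosahedron, which is 5-connected. The nonneighbors of any vertex of $B^*$ induce a wheel with five spokes, so $B^*$ has independence number 3. Since $B$ is cubic, its edge-disjoint cycles are disjoint. It has 20 vertices and girth 5, and its only 5-cycles are the faces. Four disjoint cycles would thus form an independent set in $B^*$. Hence $\nu(B)\le3$.

Consider any embedding of $W$. At most 30 faces contain $a$. At each vertex $s_e$, exactly one corner avoids the edge $as_e$. Therefore the faces avoiding $a$ correspond to edge-disjoint closed trails of $B$, and there are at most three of them. Euler's formula gives
$$\eg(W)\ge2-51+90-33=8.$$
Removing three independent vertices from $B^*$ leaves a connected set of nine faces, which contain all vertices $s_e$. By Lemma~\ref{lm-cover}, $W$ embeds into $\NN_8$.

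Let $e=uv$ be an edge of $B$, lying on the faces $f_1$ and $f_2$. Let $f_3$ and $f_4$ be the two common neighbors in $B^*$ of the antipodes of $f_1$ and $f_2$. Then $f_1f_2$ is the only edge of $B^*$ among these four faces. The other eight faces form a connected set. They contain $u$, $v$, and all edges of $B$ other than $e$. By Lemma~\ref{lm-cover}, the graph
$$W_e=(W-as_e)+au+av$$
embeds into $\NN_7$. Deleting or contracting any of the three edges of $W$ at $s_e$ gives, up to subdivision, a subgraph of $W_e$. Every edge of $W$ is incident with some $s_e$, so $W\in\Forb(\NN_7)$.
\end{proof}

Since obstructions are minimal forbidden subgraphs, our last theorem disproves the Kuratowski covering conjecture.

\begin{theorem}
For every $h\ge7$, there is a graph in $\Forb(\NN_h)$ whose edges cannot be covered by fewer than $h+1+2\lfloor(h+1)/8\rfloor$ Kuratowski subgraphs.
\end{theorem}

\begin{proof}
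All vertices of $W$ except $a$ have degree 3. Hence every Kuratowski subgraph of $W$ is a subdivision of $K_{3,3}$ and contains at most three of the thirty edges at $a$. So at least ten are needed to cover $W$.

Write $h+1=8j+i$ with $0\le i<8$. Let $G$ be the disjoint union of $j$ copies of $W$ and $i$ copies of $K_{3,3}$. By Lemma~\ref{lm-W}, $\eg(G)=h+1$. After an edge is deleted or contracted, the components embed into copies of $\NN_8$, $\NN_7$, $\NN_1$, or the sphere, whose connected sum is $\NN_h$. Thus $G\in\Forb(\NN_h)$. Covering $G$ requires at least $10j+i=h+1+2j$ Kuratowski subgraphs.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{ahl} N.~Alon, S.~Hoory, and N.~Linial. The Moore bound for irregular graphs. {\em Graphs Combin.}, 18:53--57, 2002.

\bibitem{archdeacon-1981} D.~Archdeacon. A Kuratowski theorem for the projective plane. {\em J. Graph Theory}, 5:243--246, 1981.

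\bibitem{archdeacon-1986} D.~Archdeacon. The nonorientable genus is additive. {\em J. Graph Theory}, 10:363--383, 1986.

\bibitem{meta} H.~L. Bodlaender, F.~V. Fomin, D.~Lokshtanov, E.~Penninkx, S.~Saurabh, and D.~M. Thilikos. (Meta) kernelization. {\em J. ACM}, 63(5), 2016.

\bibitem{bollobas} B.~Bollob\'as. A probabilistic proof of an asymptotic formula for the number of labelled regular graphs. {\em European J. Combin.}, 1:311--316, 1980.

\bibitem{djidjev} H.~N. Djidjev and S.~M. Venkatesan. Planarization of graphs embedded on surfaces. In {\em Graph-Theoretic Concepts in Computer Science}, LNCS 1017, pages 62--72. Springer, 1995.

\bibitem{fhrr} J.~R. Fiedler, J.~P. Huneke, R.~B. Richter, and N.~Robertson. Computing the orientable genus of projective graphs. {\em J. Graph Theory}, 20:297--308, 1995.

\bibitem{glover-1979} H.~H. Glover, J.~P. Huneke, and C.~S. Wang. 103 graphs that are irreducible for the projective plane. {\em J. Combin. Theory Ser. B}, 27:332--370, 1979.

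\bibitem{hk} S.~Houdaigoui and K.~Kawarabayashi. An almost quadratic bound for the minimal excluded minors for a surface. arXiv:2604.02796, 2026.

\bibitem{hur} S.~Hur. {\em The Kuratowski covering conjecture for graphs of order less than 10}. PhD thesis, The Ohio State University, 2008.

\bibitem{knuth} D.~E. Knuth. {\em Axioms and Hulls}. LNCS 606. Springer, 1992.

\bibitem{lins} S.~Lins. Graph-encoded maps. {\em J. Combin. Theory Ser. B}, 32:171--181, 1982.

\bibitem{lipton} R.~J. Lipton and R.~E. Tarjan. Applications of a planar separator theorem. {\em SIAM J. Comput.}, 9:615--627, 1980.

\bibitem{mohar-apex} B.~Mohar. Face covers and the genus problem for apex graphs. {\em J. Combin. Theory Ser. B}, 82:102--117, 2001.

\bibitem{mohar-skoda} B.~Mohar and P.~\v{S}koda. Cascades and obstructions of low connectivity for embedding graphs into the Klein bottle. arXiv:1406.1341, 2014.

\bibitem{mohar-book} B.~Mohar and C.~Thomassen. {\em Graphs on Surfaces}. Johns Hopkins University Press, 2001.

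\bibitem{myrvold} W.~Myrvold and J.~Woodcock. A large set of torus obstructions and how they were discovered. {\em Electron. J. Combin.}, 25(1), 2018.

\bibitem{randby} S.~P. Randby. Minimal embeddings in the projective plane. {\em J. Graph Theory}, 25:153--163, 1997.

\bibitem{gm2} N.~Robertson and P.~D. Seymour. Graph minors. II. Algorithmic aspects of tree-width. {\em J. Algorithms}, 7:309--322, 1986.

\bibitem{gm8} N.~Robertson and P.~D. Seymour. Graph minors. VIII. A Kuratowski theorem for general surfaces. {\em J. Combin. Theory Ser. B}, 48:255--288, 1990.

\bibitem{gm20} N.~Robertson and P.~D. Seymour. Graph minors. XX. Wagner's conjecture; XXIII. Nash-Williams' immersion conjecture. {\em J. Combin. Theory Ser. B}, 92:325--357, 2004; 100:181--205, 2010.

\bibitem{rst} N.~Robertson, P.~D. Seymour, and R.~Thomas. Quickly excluding a planar graph. {\em J. Combin. Theory Ser. B}, 62:323--348, 1994.

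\bibitem{seymour} P.~D. Seymour. A bound on the excluded minors for a surface. Manuscript, 1993.

\bibitem{seymour-thomas} P.~D. Seymour and R.~Thomas. Uniqueness of highly representative surface embeddings. {\em J. Graph Theory}, 23:337--349, 1996.

\end{thebibliography}

\end{document}
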